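\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial_\tau}
\begin{document}
\title{Convergence and non-convergence of the Ricci flow on geometric three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Perelman [P2] proved that the Ricci flow with surgery on a closed oriented three-manifold without aspherical factors becomes extinct in finite time, whatever the initial metric. This describes the fate of every solution for two of the eight Thurston geometries. For a third, the hyperbolic one, every solution converges after rescaling to the model metric [P1, \S 7]. For the other five, the geometrization theorem does not say whether the flow finds the geometry. Bamler [B] showed that there are only finitely many surgeries and that the curvature is $O(t^{-1})$. Lott [L] showed that such a solution converges to a model geometry provided that its diameter is $O(\sqrt t)$. Whether this diameter bound always holds on a manifold carrying a Thurston geometry was left open in these works, even for the three-torus. Lott and \v{S}e\v{s}um [L-S] obtained it for solutions with a local $T^2$ symmetry. For warped products over surfaces of higher genus they obtained convergence on the thick part of the base.

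In this paper we show that the answer is yes for flat, Nil and Sol manifolds, and no for the geometries $\mathbb H^2\times\mathbb R$ and $\widetilde{SL_2}$. In the last two cases there are open sets of initial metrics for which the flow cuts the manifold along tori, although its canonical torus decomposition is trivial. The reduced equations that we use come from [Li], [L], [L-S], and averaging along short orbits comes from the theory of collapse [C-F-G]. The shortening of a geodesic by a map stretched along its collar is familiar from the Teichm\"uller harmonic map flow [R-T]; see also [B-R].

\section{The long time behavior}

\par{\bf 1.1 Theorem.} {\it Let $M$ be a closed oriented three-manifold of flat, Nil or Sol type, and let $g(t)$, $t\ge1$, be any solution to the Ricci flow on $M$. Then $\diam(M,g(t))=O(\sqrt t)$. In the flat case $g(t)$ converges exponentially fast to a flat metric. In the other two cases the lifts of the flows $s^{-1}g(st)$ to the universal cover converge, in the pointed smooth sense as $s\to\infty$, to the homogeneous expanding soliton on Nil or Sol.}

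The last two assertions are the conclusions of [L, Theorem 1.2] for solutions with curvature $O(t^{-1})$ and diameter $O(\sqrt t)$. The curvature bound is proved in [B], so only the diameter bound needs proof; this is done in \S 3. By [B], the theorem also applies to every Ricci flow with sufficiently precise surgery on $M$, after its last surgery.

\medskip
Now let $M$ be a closed oriented Seifert manifold whose base $O$ is a hyperbolic orbifold. Consider a nonempty collection of disjoint two-sided simple closed curves in $O$, avoiding the cone points. We call it a {\it splitting system} if the components $O_1,\dots,O_n$ of its complement have negative Euler characteristic, and each curve has different components on its two sides. An essential separating curve on a closed orientable surface $\Sigma$ of genus at least two is an example. So the next theorem applies to $\Sigma\times\mathbb S^1$ and to the unit tangent bundle of $\Sigma$.

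\par{\bf 1.2 Theorem.} {\it For every splitting system there is a nonempty set of smooth metrics on $M$, open in the $C^0$ topology, such that the Ricci flow starting from any of them exists for all time without surgery and has the following properties.

(a) For some $c,C>0$ and all large $t$,
$$c\sqrt t\,\log t\le\diam(M,g(t))\le C\sqrt t\,\log t .$$

(b) For some $\alpha>0$, the torus lying over each curve of the system is isotopic to a torus whose diameter and area in $g(t)$ are $O(t^{1/2-\alpha})$.

(c) For each $j$ there are points $x_j(t)$ such that $(M,t^{-1}g(t),x_j(t))$ converges in the pointed Gromov--Hausdorff sense to a complete orbifold of finite area and curvature $-\frac12$, diffeomorphic to $O_j$.}

The proof is in \S 4 and does not use [B], [P1] or [P2]. Here is the mechanism. On $\Sigma\times\mathbb S^1$, the logarithm $u$ of the length of the fiber solves the heat equation on the base, and the metric of the base is stretched by the term $2\,du\otimes du$. Suppose that the rescaled base is nearly hyperbolic, that it has a separating geodesic of small length $\rho$, and that the values of $u$ on the two sides differ by $d$. In the time $\tau=\log t$, the flux through the collar reduces $d$ at a rate of order $\rho d$. But in the middle of the collar $|\nabla u|$ is of order $d$, so $\rho$ decreases at a rate of order $d^2\rho$. If $\rho\ll d^2$, the collar closes before $u$ can become constant. The precise form of this observation is Lemma 4.4.

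\par{\bf 1.3} {\it Remark.} For the solutions in 1.2, the eigenvalues of $t\,\Ric$ do not converge uniformly to those of the model, $(-\frac12,-\frac12,0)$. If they did, the least area in an isotopy class of incompressible tori would be at least $t^{1/2-o(1)}$, contrary to (b).

\par{\bf 1.4} {\it Remark.} We do not decide the question for the Seifert manifolds whose hyperbolic base has no splitting system, such as a torus with one cone point. Nor do we treat manifolds that carry no single Thurston geometry.

\section{Preliminaries on invariant metrics}

From now on we use the time $\tau=\log t$ and the metrics $t^{-1}g(t)$. Thus a {\it flow} is a solution to $\p g=-2\Ric-g$.

\par{\bf 2.1} Fix $\Lambda\ge1$. In this section constants depend only on $\Lambda$. There is $\theta\in(0,1]$ such that the flow $g(\tau)$ starting from a metric with $|\Rm|\le\Lambda$ exists on $[0,\theta]$ and has $|\Rm|\le2\Lambda$ there.

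We use the standard stability of the Ricci--DeTurck flow (see [S] and [B-K, Appendix A]). Let $g'$ be a smooth metric with $|g'-g(0)|\le\delta$, where $\delta$ is sufficiently small. Then the flow $g'(\tau)$ exists on $[0,\theta]$, and there is an isotopy $\Phi_\tau$, $\Phi_0=\mathrm{id}$, such that $k=\Phi_\tau^*g'(\tau)-g(\tau)$ satisfies
\begin{equation}
|k|\le C\delta\ \text{ on }[0,\theta],\qquad \|k(\theta)\|_{C^{11}}\le C\delta .
\end{equation}
The first estimate comes from the maximum principle for $|k|^2$. The second comes from interior estimates in exponential charts. So neither depends on the injectivity radius.

\par{\bf 2.2} A {\it torus structure} on $M$ is either a Seifert fibration with its local circle actions, or a $T^2$-bundle over a circle with its local $T^2$ actions. The actions are defined up to automorphisms of the group, so invariant tensors and averages are well defined. The flow preserves invariance.

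In the Seifert case let $X$ be the generator of period one, defined up to sign. We say that the orbits have {\it size} at most $\e$ if $|X|\le\e$ everywhere. A Killing field satisfies $|\nabla^2X|\le C|\Rm||X|$. So if the curvature is bounded, then $|\nabla X|\le C\e$, by interpolation along geodesics.

In the bundle case the size is the largest intrinsic diameter of an orbit. On the infinite cyclic cover an invariant metric has the form $ds^2+G(s)$, $s\in\mathbb R$, where $G(s)$ is a flat metric on $T^2$. Put $|G'|^2=\mathrm{tr}\,(G^{-1}G')^2$. The shape operator $\frac12G^{-1}G'$ solves the Riccati equation on the whole line. So a curvature bound gives $|G'|\le C$, and hence $|\nabla X|\le C|X|$ for every generator $X$ of the action.

\par{\bf 2.3 Lemma.} {\it In the situation of 2.1, assume that $g(\tau)$ is invariant and that its orbits have size at most $\e$ at time $\theta$. Then the average $g^+$ of $\Phi_\theta^*g'(\theta)$ satisfies}
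$$\|g^+-g(\theta)\|_{C^{10}}\le C\delta,\qquad \|\Phi_\theta^*g'(\theta)-g^+\|_{C^{10}}\le C\e\delta .$$

{\it Proof.} The two differences are the average $\bar k$ of $k(\theta)$, and $k(\theta)-\bar k$. The group acts by isometries of $g(\theta)$, so averaging commutes with $\nabla$ and does not increase norms. This gives the first estimate. Fix an orbit. By 2.2, every element $a$ of the group is the time one map of a generator $X$ with $|X|+|\nabla X|\le C\e$ on this orbit. So for any tensor $T$ we have there
$$|a^*T-T|\le\sup|\mathcal L_XT|\le C\e\,\|T\|_{C^1}.$$
Apply this to $T=\nabla^jk(\theta)$, $j\le10$, and use (1). $\square$

\par{\bf 2.4} The factor $\e$ allows us to iterate the lemma. Let $g(0)$ be within $\delta$, in $C^0$, of an invariant metric $\bar g(0)$. Run both flows for time $\theta$, pull $g(\theta)$ back by $\Phi_\theta$, replace $\bar g(\theta)$ by the average, and repeat. If $\e$ is small, we can continue as long as $\bar g$ has $|\Rm|\le\Lambda$ at the beginning of each step and orbits of size at most $\e$ at its end.

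We obtain a family $\bar g(\tau)$, invariant under one fixed torus structure, which is a flow except for jumps at the multiples of $\theta$. Put $\delta_i=(C\e)^i\delta$ for $i\ge0$. The jump at the end of step $i$ is at most $C\delta_i$ in $C^{10}$. Up to diffeomorphisms isotopic to the identity, $g$ is within $C\delta_i$ of $\bar g$ in $C^0$ during step $i$. If $i\ge1$, it is within $\delta_i$ of $\bar g$ in $C^{10}$ at the beginning of this step.

\par{\bf 2.5} Consider an invariant flow on a $T^2$-bundle. With $v=\frac12\log\det G$, the Ricci tensor of $ds^2+G$ is
$$-\left(v''+\tfrac14|G'|^2\right)ds^2-\tfrac12\left(G''-G'G^{-1}G'+v'G'\right).$$
After a reparametrization of the base by the flow of $-v'\partial_s$, the equations become
$$\p(ds)=\left(\tfrac14|G'|^2-\tfrac12\right)ds,\qquad \p G=G''-G'G^{-1}G'-G$$
(cf. [L-S]). Regard $G$ as a curve in the symmetric space of positive matrices, with metric $\mathrm{tr}\,(G^{-1}dG)^2$. Then $G''-G'G^{-1}G'=\nabla_sG'$, and the term $-G$ generates isometries. Let $L=\int ds$ and $N=\int|G'|\,ds$, both taken over one period. Then
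\begin{equation}
\frac{dL}{d\tau}\le-\frac12L+CN,\qquad \frac{dN}{d\tau}\le0 .
\end{equation}
The first inequality follows from $|G'|\le C$. The second follows from the first variation of length and Kato's inequality:
$$\frac{dN}{d\tau}=\int\Big\langle\nabla_s\nabla_sG',\frac{G'}{|G'|}\Big\rangle ds\le\int|G'|''\,ds=0 .$$
If $G'$ has zeros, use $(|G'|^2+\iota)^{1/2}$ in place of $|G'|$ and let $\iota\to0$.

\par{\bf 2.6} In the Seifert case we write an invariant metric as
$$h+\ell^2e^{2u-\tau}\omega^2 .$$
Here $h$ is a metric on $O$, $u$ is a function on $O$, $\ell>0$ is a constant, and $\omega$ is a connection form with $\omega(X)=1$. Let $K$ and $dA$ be the curvature and area form of $h$. Define $f$, $q$, $\sigma$ by
$$\ell e^{u-\tau/2}d\omega=f\,dA,\qquad q=|\nabla u|^2,\qquad \sigma=2K+1-q-f^2 .$$
The horizontal part of the Ricci tensor is $Kh-\nabla^2u-du\otimes du-\frac12f^2h$. Its vertical component is $-\Delta u-q+\frac12f^2$, and its mixed part has norm $\frac12|\nabla f+2f\nabla u|$. After pulling back by the flow of the horizontal lift of $-\nabla u$, the equations become
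\begin{equation}
\p h=-(\sigma+q)h+2\,du\otimes du,\qquad \p u=\Delta u-\tfrac12f^2,
\end{equation}
and $\p\omega=-d^*d\omega+2\,\iota_{\nabla u}d\omega$. It follows that $\p(dA)=-\sigma\,dA$ and
\begin{equation}
\p f=\Delta f+\left(2\Delta u-q+\sigma-\tfrac12f^2-\tfrac12\right)f .
\end{equation}
The variation formula for the curvature gives
$$\p(2K)=\Delta\sigma+2(\Delta u)^2+2\langle\nabla\Delta u,\nabla u\rangle+2K\sigma .$$
Therefore
\begin{align}
\p q&=2\langle\nabla\Delta u,\nabla u\rangle+\sigma q-q^2+O(|f|),\\
\p\sigma&=\Delta\sigma-\sigma+\sigma^2+2(\Delta u)^2+q^2+O(|f|).
\end{align}
Each error term is $f$ times a polynomial in $\sigma$ and in derivatives of order at most two of $\nabla u$ and $f$. For $f=0$ these are the equations of [Li].

\section{Proof of theorem 1.1}

\par{\bf 3.1} Passing to a finite cover, we may assume that $M$ is the three-torus, a Heisenberg nilmanifold, or a torus bundle with Anosov monodromy. We use two results of Bamler [B, Introduction, Corollary 1.2 and Theorem 1.4], stated for the rescaled metrics.

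First, the curvature of $g(\tau)$ is bounded, say $|\Rm|\le\Lambda/2$. Second, there is a function $\e(\tau)\to0$ such that for large $\tau$ one of the following holds. Either $\diam\,g(\tau)\le\e(\tau)$, or $g(\tau)$ is $(1+\e(\tau))$-bilipschitz to a metric that is invariant for a $T^2$-bundle structure over a circle, with fibers of diameter at most $\e(\tau)$.

It suffices to prove the following statement, with $C$ depending only on $\Lambda$.

{\it If $\tau_1$ is large and $\diam\,g(\tau)\ge1$ on $[\tau_1,\tau_2]$, then $\diam\,g(\tau_2)\le C\,\diam\,g(\tau_1)$.}

The diameter changes by a bounded factor in time $2\theta$, so we may disregard such a time at each end of the interval.

\par{\bf 3.2} Apply 2.1 to the flow $g$ at time $\tau_1$, taking for $g'$ the invariant metric given by 3.1. At time $\tau_1+\theta$ we get an invariant metric which is $o(1)$-close to $g$ in $C^{11}$, and whose base has length at least some $c>0$. Here $o(1)$ refers to $\tau_1\to\infty$. Start the iteration 2.4 from this metric, with $\delta=o(1)$ and with a small constant $\e$ to be chosen in 3.3.

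We claim that the iteration continues as long as $\tau\le\tau_2$. At the beginning of each step $\bar g$ is $C^2$-close to $g$, so it has $|\Rm|\le\Lambda$. Assume inductively that its base then has length at least $c$. At the end of the step the length is at least $c/C$, and we may assume that this exceeds $100\e$.

Suppose that some orbit has diameter greater than $\e$ at the end of the step. Since $|G'|\le C$, the $10\e$-neighborhood of this orbit is $(1+C\e)$-bilipschitz to the product of a flat torus and an interval. So it contains three points whose mutual distances in $g$ are $\e,\e,\sqrt2\,\e$, up to factors close to one. On the other hand, by 3.1 there is a map to a circle of length at least one which changes these distances by $o(1)$. Of three nearby points on a circle, one lies between the other two. This is a contradiction.

Hence the orbits have size at most $\e$. As $\diam\,g\ge1$, the base has length at least one at the beginning of the next step. The claim follows. It also follows that $\diam\,g$ is comparable to $L$.

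\par{\bf 3.3} Let $L_i$ and $N_i$ be the values of $L$ and $N$ at the beginning of step $i$. A jump changes $ds$ by a factor $1+O(\delta_i)$. It changes $|G'|$, which is twice the norm of the second fundamental form of the orbits, by $O(\delta_i)$. So (2) gives
$$N_{i+1}\le N_i+C\delta_iL_i,\qquad L_{i+1}\le(1+C\delta_i)\left(e^{-\theta/2}L_i+CN_i\right).$$
Since $N_i\le CL_i$, we have $L_{i+1}\le C_1L_i$, with $C_1$ independent of $\e$.

Choose $\e$ so small that $\delta_i\le(2C_1)^{-i}\delta$. Then $\sum\delta_iL_i\le2\delta L_0$, and so $N_i\le CL_0$ for all $i$. For small $\delta$ the second inequality now gives $L_{i+1}\le e^{-\theta/4}L_i+CL_0$. Therefore $L_i\le CL_0$ for all $i$. This proves the statement in 3.1, and the theorem. $\square$

\section{Proof of theorem 1.2}

\par{\bf 4.1} Give each $O_j$ a complete metric $h_0$ of finite area and curvature $-\frac12$. Let $P_j\subset O_j$ be a compact core, obtained by removing small cusp neighborhoods, and put $P=\bigcup P_j$. Then $O\setminus P$ consists of annuli without cone points, one around each curve of the system.

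By the Fenchel--Nielsen construction there are metrics $h_\rho$ on $O$, of curvature $-\frac12$, in which the curves are geodesics of length $\rho$, and which converge smoothly to $h_0$ on $P$ as $\rho\to0$. The widths of their collars tend to infinity.

Let $\eta>0$ be small. Define $u_0=j\eta$ on $O_j$ outside the $1$-neighborhood of the geodesics. In this neighborhood interpolate by a fixed smooth function of the signed distance to the geodesic. Then all derivatives of $u_0$ are $O(\eta)$, and $\int|\nabla u_0|^2dA\le C\eta^2\rho$. Choose any connection form $\omega$, and put
$$\bar g(0)=h_\rho+\ell^2e^{2u_0}\omega^2 .$$
We show that the theorem holds for all smooth metrics $g(0)$ with $|g(0)-\bar g(0)|<\delta$.

The parameters are chosen small in the order $\eta,\rho,\ell,\delta$. Until 4.7, the constants $c,C$ depend only on $O$, $P$ and $h_0$. We write $\nu$ for quantities that can be made arbitrarily small, with $\eta$ fixed, by the choice of $\rho,\ell,\delta$. Note that at $\tau=0$ the function $f$ and its derivatives tend to zero with $\ell$.

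\par{\bf 4.2} Run the iteration 2.4 with $\Lambda=10$, and write $\bar g(\tau)$ in the gauge of 2.6. Consider the maximal time interval on which
\begin{gather}
|\Rm|\le10,\qquad |\nabla u|\le1,\qquad |f|\le1,\qquad |\sigma|\le\tfrac1{10},\qquad |u|\le(n+1)\eta,\\
\tfrac12h_0\le h\le2h_0\ \text{ on }P,\qquad |u-j\eta|\le\tfrac1{10}\eta\ \text{ on }P_j .
\end{gather}
We shall improve each of these inequalities by a definite amount, which will show that the interval is infinite.

On this interval the orbits have size at most $2\ell$. So the iteration continues, and $\delta_i\le e^{-i\theta}\delta$. The first eight derivatives of $\Rm$ are bounded by $C$. Indeed, this holds initially, Shi's estimates give it at the end of each step, the jumps are small in $C^{10}$, and such bounds persist during a step.

The components of $\nabla X/|X|$ are given by $\nabla u$ and $f$, and $\nabla^2X=\Rm*X$. Hence $\nabla u$, $f$, $K$ and their first four derivatives are bounded by $C$. The jump at the end of step $i$ changes $h,u,f,q,\sigma$ by at most $C\delta_i$. In the differential inequalities below, the jumps are absorbed in an error term $\nu e^{-\tau/4}$.

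\par{\bf 4.3} {\it Pointwise estimates.} Interpolate, along geodesics, between $|u|\le C\eta$ and the bounds on the derivatives of $u$. This gives
$$|\nabla u|+|\nabla^2u|\le C\eta^{1/2}.$$
So the coefficient of $f$ in (4) is at most $-\frac14$, and the maximum principle gives
$$|f|\le\nu e^{-\tau/4}.$$
By (3), it follows that $|u|\le n\eta+\nu$. Initially $\sigma=-q-f^2$. Since $|\sigma|\le\frac1{10}$, the maximum principle applied to (6) gives $|\sigma|\le C\eta$. Also $|\nabla f|\le\nu$ by interpolation.

Thus the curvature of $\bar g$ is within $C\eta^{1/2}$ of that of the product of a line and a surface of curvature $-\frac12$. All the inequalities (7) are improved. Moreover $K\le-\frac14$, so the area of $O$ is at most $C$ by the Gauss--Bonnet theorem.

\medskip
Put
$$E=\int_Oq\,dA,\qquad D=\int_O\left(2(\Delta u)^2+q^2\right)dA .$$
The base will have small eigenvalues, so $\int(\Delta u)^2$ alone does not control $E$. The quartic term makes up for this.

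\par{\bf 4.4 Lemma.} {\it At each time of the interval, $D\ge c\eta^2E$.}

{\it Proof.} Choose slightly smaller cores $P'\subset\mathrm{int}\,P$, and let $A$ be one of the annuli of $O\setminus P'$. The universal orbifold cover of $O$ is a complete simply connected surface with $K\le-\frac14$. The generator of $\pi_1A$ acts on it as a translation along an axis. The gradient of the Busemann function of one end of this axis is invariant under the translation. It descends to a vector field $V$ on $A$ with
\begin{equation}
|V|=1,\qquad \mathrm{div}\,V\ge\tfrac12 .
\end{equation}
Integrating $\mathrm{div}(w^2V)$, we get $\int w^2\le16\int|\nabla w|^2$ for functions $w$ supported in $A$. Take a fixed cutoff function, equal to zero near $P'$ and to one outside $P$. By (8) its gradient is bounded, and we conclude that every Lipschitz function $w$ on $O$ satisfies
$$\int_Ow^2\le C\int_O|\nabla w|^2+C\int_Pw^2 .$$

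Let $a_j$ be the mean of $u$ over $P_j$, so that $|a_j-j\eta|\le\eta/10$. Take $w=\min_j|u-a_j|$. Then $|\nabla w|\le|\nabla u|$. By (8) and the Poincar\'e inequality on each $P_j$, we have $\int_Pw^2\le CE$. Hence
\begin{equation}
\int_Ow^2\le C_2E .
\end{equation}

Let $J$ be the union of the intervals $(a_j+\eta/4,\ a_{j+1}-\eta/4)$, $1\le j<n$. Each of them has length at least $0.3\eta$. Define a continuous function $\psi$ on $\mathbb R$ as follows. On the component of $\mathbb R\setminus J$ containing $a_j$ put $\psi(x)=x-a_j$, and on each interval of $J$ let $\psi$ be linear. Then $\psi'=1$ outside $J$, $\psi'\ge-2$ on $J$, and $|\psi(u)|\le w$.

Put $E_J=\int_{\{u\in J\}}q$. By (10),
$$E-3E_J\le\int\psi'(u)\,q=-\int\psi(u)\Delta u\le(C_2E)^{1/2}\,\|\Delta u\|_{L^2}.$$
If $E_J\le E/6$, it follows that $\int(\Delta u)^2\ge E/(4C_2)$, and we are done.

Suppose that $E_J>E/6$. On the set $\{u\in J\}$ we have $w\ge\eta/4$, so by (10) this set has area at most $16C_2E/\eta^2$. The Cauchy--Schwarz inequality gives
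$$\int q^2\ge\frac{\eta^2E_J^2}{16C_2E}\ge\frac{\eta^2E}{576\,C_2}.\qquad\square$$

\par{\bf 4.5} {\it Integral estimates.} Integrate (5) and (6), using $\p(dA)=-\sigma\,dA$, and Kato's inequality for $|\sigma|$. The terms $\sigma q$ and $\sigma|\sigma|$ cancel against the change of the area form, and we get
$$\frac{dE}{d\tau}\le-D+\nu e^{-\tau/4},\qquad \frac d{d\tau}\int|\sigma|\le-\int|\sigma|+D+\nu e^{-\tau/4}.$$
Put $Z=2E+\int|\sigma|$. By the lemma,
$$\frac{dZ}{d\tau}\le-\beta Z+\nu e^{-\tau/4},\qquad \beta=c\eta^2<\tfrac18 .$$
By 4.1 we have $Z(0)\le\nu$. Therefore
\begin{equation}
Z(\tau)\le\nu e^{-\beta\tau}.
\end{equation}

\par{\bf 4.6} By (8) and volume comparison, a ball of radius $r\le1$ whose center is at distance at most $R$ from $P$ has area at least $ce^{-CR}r^2$. The functions $q$ and $\sigma$ are uniformly Lipschitz, and their $L^1$ norms are at most $Z$. Hence
\begin{equation}
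q+|\sigma|\le Ce^{CR}Z^{1/3}\quad\text{on the $R$-neighborhood of }P .
\end{equation}
Interpolating between (12) with $R=1$ and the bound on $\nabla^3u$, we get $|\Delta u|\le CZ^{1/12}$ on $P$.

Now (3) and (11) show that the total variation in time of $h$ and $u$ on $P$, jumps included, is at most $\nu$. This improves (8). So the iteration continues forever, the flow $g$ exists for all time, and all the estimates above hold on $[0,\infty)$. Moreover, $h(\tau)$ converges on $P$ to a metric $h_\infty$. The convergence holds in $C^3$, by interpolation in (3), and $h_\infty$ has curvature $-\frac12$.

\par{\bf 4.7} It remains to verify (a), (b) and (c). From now on constants may depend on the initial metric. By 2.4, up to diffeomorphisms isotopic to the identity, $g(\tau)$ is $(1+Ce^{-\tau})$-bilipschitz to $\bar g(\tau)$. The latter is a Riemannian submersion over $h(\tau)$ with fibers of length at most $Ce^{-\tau/2}$. So it is enough to study $h(\tau)$.

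Let $A$ be an annulus of $O\setminus P$. Its boundary circles lie in different cores. So by (8) there is an interval of length $0.8\eta$ whose regular values give level sets of $u$ separating these two circles. Each such level set contains an embedded loop isotopic to the corresponding curve of the system. By the coarea formula, one of these loops has length at most
$$C\int_A|\nabla u|\le CE^{1/2}\le Ce^{-\beta\tau/2}.$$
The torus over this loop has diameter at most $Ce^{-\beta\tau/2}$ and area at most $Ce^{-(1+\beta)\tau/2}$. Undoing the rescaling, we get (b) with $\alpha=\beta/2$.

Let $x$ be a point of such a loop. The loop has infinite order in the orbifold fundamental group of $O$. So the unit ball around $x$ is covered at least $ce^{\beta\tau/2}$ times by a ball of radius two in the universal cover, and its area is at most $Ce^{-\beta\tau/2}$. The area bound in 4.6 now gives
\begin{equation}
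\mathrm{dist}(x,P)\ge c\tau-C .
\end{equation}
This is the lower bound in (a).

For the upper bound, let $m(r)$ be the area of the set of points at distance more than $r$ from $P$. By (9) and the divergence theorem, $m\le-2m'$ almost everywhere, so $m(r)\le Ce^{-r/2}$. Since $|\p h|\le C$, every unit ball has area at least $ce^{-C\tau}$. So every point is within $C(\tau+1)$ of $P$. As $O$ is connected and the cores have bounded diameters, (a) follows.

Finally, take any sequence $\tau\to\infty$ and a base point in $P_j$. A subsequence of $(O,h(\tau))$ converges to a complete orbifold $Y$ of finite area, containing $(P_j,h_\infty)$. By (11) and (12), $Y$ has curvature $-\frac12$.

Since $K<0$, a loop of bounded length that is trivial in $O$ contracts within a bounded distance. So the fundamental group of $Y$ injects into that of $O$. By (13), a bounded neighborhood of $P_j$ eventually misses all the short loops, and these cut out an isotopic copy of $O_j$. Hence $P_j\subset Y$ induces an isomorphism of orbifold fundamental groups. It follows that $Y$ is diffeomorphic to $O_j$, and that it is the quotient of the hyperbolic plane by the holonomy group of $(P_j,h_\infty)$. In particular $Y$ does not depend on the subsequence. This proves (c), and the theorem. $\square$

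\section*{References}

\par[B] R.~Bamler, Long-time behavior of 3-dimensional Ricci flow: Introduction and parts A--D. Geom. Topol. 22 (2018), 757--1068.
\par[B-K] R.~Bamler, B.~Kleiner, Uniqueness and stability of Ricci flow through singularities. Acta Math. 228 (2022), 1--215.
\par[B-R] R.~Buzano, M.~Rupflin, Smooth long-time existence of harmonic Ricci flow on surfaces. J. London Math. Soc. 95 (2017), 277--304.
\par[C-F-G] J.~Cheeger, K.~Fukaya, M.~Gromov, Nilpotent structures and invariant metrics on collapsed manifolds. J. Amer. Math. Soc. 5 (1992), 327--372.
\par[Li] B.~List, Evolution of an extended Ricci flow system. Comm. Anal. Geom. 16 (2008), 1007--1048.
\par[L] J.~Lott, Dimensional reduction and the long-time behavior of Ricci flow. Comment. Math. Helv. 85 (2010), 485--534.
\par[L-S] J.~Lott, N.~\v{S}e\v{s}um, Ricci flow on three-dimensional manifolds with symmetry. Comment. Math. Helv. 89 (2014), 1--32.
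\par[P1] G.~Perelman, Ricci flow with surgery on three-manifolds. arXiv:math/0303109.
\par[P2] G.~Perelman, Finite extinction time for the solutions to the Ricci flow on certain three-manifolds. arXiv:math/0307245.
\par[R-T] M.~Rupflin, P.~Topping, Teichm\"uller harmonic map flow into nonpositively curved targets. J. Diff. Geom. 108 (2018), 135--184.
\par[S] M.~Simon, Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature. Comm. Anal. Geom. 10 (2002), 1033--1074.

\end{document}
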